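\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\OO}{{\cal O}}
\begin{document}

\begin{center}
\large\bf Mori fibre structures on smooth\\
Fano hypersurfaces of higher index
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
We prove that every structure of a Mori fibre space on an arbitrary
smooth Fano hypersurface of degree $d\geq (M+4)/2$ in $\PP^{M+1}$
extends to a Fano fibration on a birational model of the ambient
space. Its base has dimension at most $2r+O(M^{0.525})$, where $r$
is the Fano index. Up to the factor two and the error term, this is
the bound conjectured by Pukhlikov, in the whole conjectured range
of degrees. We also prove that every rational smooth cubic fourfold
is taken to a hyperplane by a Cremona transformation. The proof uses
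the minimal model program on the ambient space and the Chow groups
of the square of a generic hypersurface.

Bibliography: 21 titles.
\end{quote}

\section*{Introduction}

{\bf 0.1. Statement of the main results.} Let $M\geq 3$ and let
$V=\{f=0\}$ be a smooth complex hypersurface of degree $d\leq M+1$
in $\PP=\PP^{M+1}$. It is a Fano variety of index
$$
r=M+2-d.
$$
No assumption of general position is made on $V$. By a {\it Mori
fibre space} we mean an extremal contraction $\lambda\colon Y\to S$
of a projective $\QQ$-factorial terminal variety, with
$\dim S<\dim Y$ and $-K_Y$ relatively ample. The base may be a point.

A general linear projection fibres $V$ over $\PP^{r-1}$ into Fano
hypersurfaces. Pukhlikov \cite[Conjecture 1]{P} conjectured that for
$d\geq[(M+5)/2]$, that is, for $d-r\geq 2$, no rationally connected
fibration on $V$ has a base of larger dimension. Our first result
bounds the base throughout this range.

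{\bf Theorem 1.} {\it Let $p\leq d-r$ be a prime and
$V\dashrightarrow S$ a dominant rational map with uniruled general
fibre. Then}
$$
\dim S\leq M+2-p=2r+(d-r-p).
$$

The bound comes from the fact that all Mori structures on $V$ are
induced from the ambient space.

{\bf Theorem 2.} {\it Assume that $d-r\geq 2$. Let
$\chi\colon V\dashrightarrow Y$ be a birational map onto a Mori fibre
space $\lambda\colon Y\to S$. Then $Y$ is a $\QQ$-Cartier divisor on
a projective variety $Z$ with canonical singularities, such that
$K_Z+2Y\sim 0$ and there is a commutative diagram
$$
\begin{array}{ccccc}
V & \stackrel{\chi}{\dashrightarrow} & Y &
\stackrel{\lambda}{\longrightarrow} & S\\
\cap & & \cap & & \|\\
\PP & \stackrel{\Phi}{\dashrightarrow} & Z &
\stackrel{\mu}{\longrightarrow} & S,
\end{array}
$$
where $\Phi$ is birational and $-K_Z$ is $\mu$-ample.}

{\bf Corollary 1.} {\it Assume that $d-r\geq 2$.

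{\rm (i)} The base of every rationally connected fibration on $V$
has dimension at most $2r+O(M^{0.525})$, with an absolute constant.
If $d-r$ is prime, the dimension is at most $2r$.

{\rm (ii)} If $d\geq (M+7)/2$, then $V$ is birational neither to a
conic bundle nor to a del Pezzo fibration.}

{\bf Proof of the corollary.} For (i), combine Theorem 1 with the
existence of a prime in $[x-x^{0.525},x]$ for large $x$ \cite{BHP}.
For (ii), take $p=5$. Q.E.D.

The method still works for $d-r\in\{0,1\}$, which includes the cubics
of dimensions three and four.

{\bf Theorem 3.} {\it Assume that $d\geq r$.

{\rm (i)} Every birational map from $V$ onto a smooth hypersurface
$V'\subset\PP$ of the same degree is the restriction of a Cremona
transformation of $\PP$. In particular, this holds for every element
of $\mathop{\rm Bir}V$.

{\rm (ii)} If $V$ is rational, then $d-r\leq 1$ and some Cremona
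transformation maps $V$ birationally onto a hyperplane.

{\rm (iii)} A smooth cubic fourfold $V$ is rational if and only if
there are a closed set $\Sigma\subset V$ of dimension at most two and
a family of rational curves in $\PP^5$, parametrized by a rational
fourfold, with the following properties. Exactly one curve passes
through a general point of $\PP^5$. A general curve meets
$V\setminus\Sigma$ in exactly one point, transversally, and these
points are dense in $V$.}

Thus a curve of the family, if it has degree $e$, meets the cubic
with total multiplicity $3e-1$ along $\Sigma$.

{\bf Remark 1.} We do not prove the sharp inequality
$\dim S\leq r-1$. The conjecture also asserts that equality occurs
only for linear projections, and that part needs a correction. For
$r=3$ and general coordinates, the map
$V\dashrightarrow\PP^1\times\PP^1$ given by $(x_0:x_1)$ and
$(x_2:x_3)$ has Fano fibres, but their linear spans have no common
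subspace of codimension three.\vspace{0.3cm}

{\bf 0.2. Pairs attached to a pluricanonical form.} It will be
essential to work over a non-closed field. Fix a finitely generated
extension $k$ of $\CC$, an integer $\theta\geq 1$ with
$m=\theta r\leq d$, and a non-zero form
$g\in k[x_0,\dots,x_{M+1}]$ of degree $d-m$. Complex varieties are
regarded as $k$-varieties by extension of scalars. Set
$$
\Omega=\sum_i(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge
\dots\wedge dx_{M+1},\qquad
\omega=\frac{g\,\Omega^{\otimes\theta}}{f^{\theta+1}}.
$$
Since $\omega$ has degree zero, it is a rational pluricanonical form
on $\PP$.

{\bf Definition 1.} An {\it $\omega$-pair} $(X,W)$ consists of a
normal projective variety $X$, a birational map
$\PP\dashrightarrow X$, and a $\QQ$-Cartier prime divisor $W$ which
is the birational transform of $V$. We require that $(X,W)$ be
canonical and that
$$
{\rm div}_X\,\omega=-(\theta+1)W.
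$$
The pair is {\it regular} if $W$ is smooth and lies in the smooth
locus of $X$. It is {\it ruled} if there is a morphism $X\to B$ with
generic fibre $\PP^1$ such that $W\to B$ is birational.

For every $\omega$-pair, $X$ has canonical singularities, $W$ is
normal \cite[5.51]{KM}, and
\begin{equation}\label{K}
K_X\sim_{\QQ}-\alpha W,\qquad K_X+W\sim_{\QQ}-\frac1\theta W,\qquad
\alpha=1+\frac1\theta\in(1,2].
\end{equation}

We use the cone, contraction and base point free theorems \cite{KM}
and the results of \cite{BCHM} over $k$. They follow from the
relative versions over a complex variety with function field $k$.
A birational contraction is {\it $D$-non-positive} if, on a common
resolution, the pull back of $D$ minus the pull back of its direct
image is effective. Theorems 1--3 will be deduced from the following
statement.

{\bf Theorem 4.} {\it Let $\chi\colon V\dashrightarrow Y$ be a
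birational map onto a complex Mori fibre space
$\lambda\colon Y\to S$. Then there is an $\omega$-pair $(Z,W_Z)$ for
which one of the following holds:

{\rm (a)} the pair is ruled;

{\rm (b)} $W_Z=Y$, the map $\PP\dashrightarrow Z$ restricts to
$\chi$, and $\lambda$ extends to a morphism $\mu\colon Z\to S$ with
connected fibres such that $-K_Z$ is $\mu$-ample.

\noindent Moreover, if $d=r$, then there are a terminal variety $X$,
a $K_X$-non-positive birational contraction $X\dashrightarrow Z$ and
a compatible morphism $X\to\PP$ which is an isomorphism outside a
closed set $\Sigma\subset V$ of dimension at most
$M-2$.}\vspace{0.3cm}

{\bf 0.3. Plan of the proof.} In Sec.~1 we derive Theorems 1 and 2
from Theorem 4. We let $g$ vanish on the generic hypersurface $G$ of
degree $p$. As $\omega$ has no zeros on an $\omega$-pair, $G$ is
exceptional over $Z$, and a fibration on $Z$ induces a fibration on
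$G$. The arithmetic of $G$ over $k$ then excludes the case (a) and
bounds the dimension of the fibres in the case (b). In Sec.~2 we
derive Theorem 3.

Theorem 4 is proved in Sec.~3 and 4. We lift a resolution $W\to V$
of $\chi$ to a regular $\omega$-pair $(X,W)$. The main step is to show
that a divisor which is ample on $W$ becomes nef on $X$ after
modifications away from $W$, unless the pair becomes ruled. A minimal
model program on $X$ then contracts $W$ onto $Y$.\vspace{0.3cm}

{\bf 0.4. Historical remarks.} Every smooth hypersurface of index one
is birationally superrigid; this line of work began with \cite{IM}
and was completed in \cite{dF}. For index two, Pukhlikov \cite{P}
proved his conjecture for Zariski general hypersurfaces of dimension
at least 14. These results are sharper than Theorem 1 in their cases.
They use the method of maximal singularities, which we do not use.

For very general hypersurfaces, Koll\'ar \cite{K95} excluded conic
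bundle structures when $d$ is at least about $3M/4$; see
\cite{CCJS,F} for refinements. Very general hypersurfaces of degree
at least four are now known to be stably irrational (see \cite{BBPZ}
and the references there), and the very general cubic fourfold is
irrational \cite{KKPY}. We know of no earlier bound like that of
Theorem 1 for all smooth hypersurfaces with $r$ comparable to $M$.

Birational subvarieties of codimension at least two are Cremona
equivalent, whereas birational divisors need not be \cite{MP}. Russo
and Staglian\`o \cite{RS} introduced congruences of $(3e-1)$-secant
curves to prove that certain cubic fourfolds are rational. Theorem
3 (iii) shows that every rational cubic fourfold has such a
congruence, if $\Sigma$ is allowed to be an arbitrary closed set and
intersections are counted with multiplicities.

Several of our tools have earlier models. The comparison of the nef
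cones of a variety and a divisor through extremal rays is due to
Wi\'sniewski \cite{W}; for the extension of {\it morphisms} from ample
divisors see the survey \cite{BI}. The estimate in Lemma 4.2 is an
argument of Mori \cite{Mo}. Lemma 1.1 combines the standard
computation of generically defined cycles with the idea of
incompressibility. The use of Todd denominators follows
\cite{Za,ELW}.

\section{The generic hypersurface as an exceptional divisor}

In this section we assume Theorem 4 and prove Theorems 1 and 2. Fix a
prime $p\leq d-r$. Let $g_0$ be the form of degree $p$ with
independent variables as coefficients, and let $k$ be the field that
they generate over $\CC$. Take
$$
\theta=1,\qquad g=g_0\,x_0^{d-r-p},\qquad G=\{g_0=0\}\subset\PP_k,
\qquad v={\rm ord}_G.
$$
Since $\omega$ vanishes along $G$, {\it the centre of $v$ on any
$\omega$-pair has codimension at least two.}\vspace{0.3cm}

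{\bf 1.1. Zero-cycles on the fibres of $G$.}

{\bf Lemma 1.1.} {\it Let $k\subset K\subset k(G)$ be a field of
transcendence degree less than $M$ over $k$. Let $F$ be a projective
$K$-variety with function field $k(G)$, such that the natural map
$F\dashrightarrow G$ is a morphism. Then the degree over $K$ of every
closed point of $F$ is divisible by $p$.}

{\bf Proof.} Two distinct points impose independent conditions on
forms of degree $p$. Hence the triples $(x,y,h)$ with $x\neq y$,
$\deg h=p$ and $h(x)=h(y)=0$ form a vector bundle over the complement
of the diagonal in $\PP\times\PP$. Its Chow groups are generated by
monomials in the two hyperplane classes $h_1,h_2$. The same is
therefore true for its generic fibre over the space of forms, which
is $(G\times G)\setminus\Delta_G$. So every $M$-dimensional cycle on
$G\times G$ is rationally equivalent to
$$
a\Delta_G+\sum_{i=0}^M b_ih_1^ih_2^{M-i},\qquad a,b_i\in{\mathbb Z}.
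$$
Its degrees over the two factors are $a+pb_0$ and $a+pb_M$. In
particular, they are congruent modulo $p$.

Let $L$ be the residue field of a closed point of $F$. The generic
point of $G$ and the morphism $\mathop{\rm Spec}L\to G$ give a
morphism
$$
\mathop{\rm Spec}(k(G)\otimes_KL)\to G\times G.
$$
The closure of its direct image is an $M$-dimensional cycle of degree
$[L:K]$ over the first factor. Its degree over the second factor is
zero, because $L$ has transcendence degree less than $M$. Hence $p$
divides $[L:K]$. Q.E.D.\vspace{0.3cm}

{\bf 1.2. Exclusion of the ruled case.} We use the theorem of Zariski
and Abhyankar that the restriction of a divisorial valuation to a
subfield containing $k$ is trivial or divisorial.

{\bf Lemma 1.2.} {\it For the form $\omega$ chosen above, no
$\omega$-pair is ruled.}

{\bf Proof.} Assume that $X\to B$ is a ruled pair, so that
$k(X)=k(B)(t)$ and $\dim B=M$. The centre of $v$ on $X$ has dimension
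at most $M-1$, so it does not dominate $B$. Thus $v$ restricts to a
divisorial valuation of $k(B)$, whose residue field $K_0$ has
transcendence degree $M-1$. The ruled residue theorem \cite{O} says
that the residue field of any extension of a valuation from $k(B)$
to $k(B)(t)$ is either algebraic over $K_0$, or of the form $K(t')$
with $K$ finite over $K_0$. Therefore $k(G)=K(t')$. This contradicts
Lemma 1.1 for $F=\PP^1_K$. Q.E.D.

{\bf Proof of Theorem 2.} Take $p=2$. By Lemma 1.2, the case (b) of
Theorem 4 holds. This gives the required diagram over $k$. Spread it
out over an open subset of the space of forms $g_0$ and take the
fibre over a general complex point. Q.E.D.\vspace{0.3cm}

{\bf 1.3. Proof of Theorem 1.} Resolve the given map and run a
minimal model program over $S$. This produces a Mori fibre space
whose base has dimension at least $\dim S$. So we may assume that $S$
is the base of a Mori fibre space birational to $V$. By Theorem 4 and
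Lemma 1.2 we obtain $\mu\colon Z\to S$. Its generic fibre $Z_\eta$ is
a Fano variety with canonical singularities, and hence is uniruled.

Let $K_0\subset k(G)$ be the residue field of $v|_{k(S)}$. We claim
that $k(G)$ is the function field of a uniruled $K_0$-variety of
dimension at most $M-\dim S+1$.

If $v$ is trivial on $k(S)$, then $K_0=k(S)$ and $v$ defines an
exceptional divisor over $Z_\eta$, of dimension $M-\dim S$. It is
uniruled, because the fibres of a resolution of canonical
singularities are rationally chain connected \cite{HM}.

Otherwise $v|_{k(S)}$ is divisorial, and $K_0$ has transcendence
degree $\dim S-1$. Over its valuation ring there is a normal
projective model of $Z_\eta$ on which $v$ is a component of the
special fibre. Every component of a degeneration of a uniruled
variety is uniruled \cite[IV.1]{K96}. This proves the claim.

Replace $K_0$ by its algebraic closure in $k(G)$ and run a minimal
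model program over it. We obtain a field $K$ over which $k(G)$ is the
function field of a terminal Fano variety of dimension $n$, where
$$
1\leq n\leq M-\dim S+1.
$$
Let $F$ be a resolution of that variety which admits a morphism to
$G$. Then
$$
1=\chi(F,\OO_F)=\deg {\rm td}_n(F).
$$
The class ${\rm td}_n$ is a polynomial in the Chern classes whose
denominators involve only primes not exceeding $n+1$. By Lemma 1.1,
all Chern numbers of $F$ are divisible by $p$. Hence
$p\leq n+1\leq M-\dim S+2$. Q.E.D. for Theorem 1.

\section{Cremona transformations}

In this section we assume Theorem 4 and prove Theorem 3. We first
determine $Z$ when $Y$ is a projective space or a
hypersurface.\vspace{0.3cm}

{\bf 2.1. Extensions of a hypersurface.}

{\bf Lemma 2.1.} {\it Assume that the case {\rm (b)} of Theorem 4
holds and $S$ is a point.

{\rm (i)} If $Y=\PP^M$, then $Z$ is a projective cone over $Y$.

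{\rm (ii)} If $Y=\{f'=0\}\subset\PP$ is smooth of degree $d$ and
$2m>d$, then
$$
Z=\{f'(x)=u\,g'(x)\}\subset\PP(1^{M+2},m),\qquad Y=\{u=0\},
$$
for some form $g'$. For $g'=0$ this is a cone over $Y$.

{\rm (iii)} If $Z$ is a cone in {\rm (i)} or {\rm (ii)}, then the
blow up of its vertex is crepant and gives a ruled $\omega$-pair.}

{\bf Proof.} We first show that $Y$ is Cartier. Since $(Z,Y)$ is
canonical, $Z$ is smooth at the generic point of every divisor of $Y$
\cite[4.5]{KM}. Take the local cyclic cover of $Z$ defined by $Y$ at
a geometric point $y\in Y$. Its degree is the Cartier index of $Y$,
it has one point over $y$, and it is \'etale wherever $Y$ is Cartier.
The preimage of $Y$ is normal \cite[5.20, 5.51]{KM} and is \'etale
over $Y$ in codimension one. As $Y$ is smooth, purity shows that it
is \'etale over $Y$. Hence the index is one.

By (\ref{K}) and adjunction, $\OO_Y(Y)=\OO_Y(e)$, where
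$e=\theta(M+1)$ in (i) and $e=m$ in (ii). Let $\widehat Z$ be the
formal completion along $Y$. Since $M\geq3$, the groups
$H^1(\OO_Y(j))$ and $H^2(\OO_Y(j))$ vanish for all $j$. So line
bundles extend uniquely from $Y$ to $\widehat Z$, and their sections
extend as well. Let ${\cal L}$ extend $\OO_Y(1)$. Then
${\cal L}^e\cong\OO_{\widehat Z}(Y)$. Put
$R_j=H^0(\widehat Z,{\cal L}^j)$, and let $u\in R_e$ be the equation
of $Y$. We have $R_j=0$ for $j<0$, and exact sequences
$$
0\to R_{j-e}\stackrel{u}{\to}R_j\to H^0(\OO_Y(j))\to 0.
$$
By Kawamata--Viehweg vanishing, $H^1(Z,\OO(jY))=0$ for $j\geq 0$.
Induction on $j$ now shows that $H^0(Z,\OO(jY))\to R_{je}$ is
bijective. Since $Y$ is ample, $Z=\mathop{\rm Proj}R$.

In the case (i) the exact sequences give $R=k[x_0,\dots,x_M,u]$. In
the case (ii) they give $R=k[x_0,\dots,x_{M+1},u]/(\Psi)$, where
$\Psi$ has degree $d$ and $\Psi\equiv f'\bmod u$. As $2m>d$, the
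polynomial $\Psi$ is at most linear in $u$.

Finally, the blow up of the vertex of the cone is a $\PP^1$-bundle
over $Y$, with an exceptional section $Y_0$. On it
${\rm div}\,\omega=-(\theta+1)Y+bY_0$. This divisor has degree
$-2\theta$ on a fibre, so $b=1-\theta$. Since $Z$ is canonical,
$b\geq0$. Hence $b=0$, which proves (iii). Q.E.D.\vspace{0.3cm}

{\bf 2.2. Proof of Theorem 3.} Take $k=\CC$, $\theta=[d/r]$ and any
$g$. Then $2m\geq(\theta+1)r>d$. If a ruled $\omega$-pair exists,
then $V$ has the following property:
\begin{quote}
$(*)$ there is a birational map $\PP\dashrightarrow V\times\PP^1$
which restricts to the identity $V\to V\times\{0\}$.
\end{quote}
A hyperplane also has this property. Clearly, every birational map
between two hypersurfaces with the property $(*)$ extends to a
Cremona transformation.

(i) Apply Theorem 4 to $\chi\colon V\dashrightarrow V'$. In the case
(b) with $g'\neq0$, the projection $Z\dashrightarrow\PP$ forgetting
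$u$ is birational and restricts to the identity on $V'$, so $\chi$
extends. In all other cases $V$ satisfies $(*)$, by Lemma 2.1.
Likewise, either $\chi^{-1}$ extends or $V'$ satisfies $(*)$. In
every case $\chi$ extends.

(ii) Take $Y=\PP^M$. By Theorem 4 and Lemma 2.1, a ruled
$\omega$-pair exists, so $V$ satisfies $(*)$. The same argument gives
a ruled pair for every choice of $k$, $\theta$ and $g$. By Lemma 1.2
this is impossible if $d-r\geq2$.

(iii) Here $d=r=3$. Assume that $V$ is rational, and let $X$ and
$\Sigma$ be as in Theorem 4. Let $Z'\to B$ be the ruled pair found in
(ii), so that $Z'$ is $Z$ or the blow up of the vertex of $Z$. In the
second case $Y_0$ has discrepancy zero over $Z$, hence non-positive
discrepancy over $X$. As $X$ is terminal, $Y_0$ is a divisor on $X$.
Thus in both cases $X\dashrightarrow Z'$ is a birational contraction.
Its inverse is an open embedding outside a set of codimension at
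least two, which cannot dominate $B$. So a general fibre of $Z'\to B$
is a curve on $X$ meeting the transform of $V$ once, transversally,
at a general point. The images of these curves in $\PP^5$ form the
required family, and $B$ is birational to $V$.

Conversely, such a family with base $B$ defines a map
$\PP^5\dashrightarrow B$. Its restriction to $V$ is inverse to the
map taking a curve to its point on $V\setminus\Sigma$. Hence $V$ is
rational. Q.E.D. for Theorem 3.

\section{Extension of Mori structures. I.\\ Construction of regular pairs}

In this section we begin the proof of Theorem 4 by placing a
resolution of $\chi$ in a regular $\omega$-pair.\vspace{0.3cm}

{\bf 3.1. The initial pair.} Set
$$
X_g=\{u\,g(x)=f(x)\}\subset\PP(1^{M+2},m).
$$
The projection $X_g\dashrightarrow\PP$ is birational and identifies
the ample divisor $\{u=0\}$ with $V$. If $m=d$, it is an isomorphism.

{\bf Lemma 3.1.} {\it $(X_g,V)$ is a regular $\omega$-pair.}

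{\bf Proof.} The divisor $V$ is smooth and Cartier, so $X_g$ is
smooth along $V$. As $V$ is ample, $X_g$ has only finitely many
singular points. Being Cohen--Macaulay, it is normal. Up to sign,
$\Omega/g$ is the Poincar\'e residue generating the sheaf
$\OO_{X_g}(K_{X_g})(m+r)$, and
$$
\omega=(\Omega/g)^{\otimes\theta}/u^{\theta+1}.
$$
So ${\rm div}\,\omega=-(\theta+1)V$.

The pair is canonical near $V$. Let $v$ be a divisorial valuation
whose centre on $X_g$ is not contained in $V$. Write $v(f)$ and
$v(g)$ for its values on local equations at its centre on $\PP$.
Since $u=f/g$, we have $v(g)\geq v(f)$. The discrepancy of $v$ is
$$
a(v,X_g)=a(v,\PP)+\frac{v(g)-(\theta+1)v(f)}{\theta}
\geq a(v,\PP)-v(f)\geq0.
$$
The last inequality holds because $(\PP,V)$ is canonical and
$v\neq{\rm ord}_V$. Q.E.D.\vspace{0.3cm}

{\bf 3.2. Lifting a blow up.}

{\bf Lemma 3.2.} {\it Let $(X,W)$ be a regular $\omega$-pair and
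$C\subset W$ a smooth subvariety of codimension $c\geq2$ in $W$. Set
$w=\theta(c-1)$. Then the blow up $\pi\colon X^+\to X$ of the ideal
${\cal I}_W+{\cal I}_C^{\,w}$ gives a regular $\omega$-pair
$(X^+,W^+)$, where $W^+$ is the blow up of $W$ along $C$. Over $C$
the variety $X^+$ has terminal quotient singularities.}

{\bf Proof.} Choose local coordinates with $W=\{z_0=0\}$ and
$C=\{z_0=\dots=z_c=0\}$. Then $\pi$ is the weighted blow up with
weights $(w,1,\dots,1)$. The charts of $z_1,\dots,z_c$ are smooth.
They cover $W^+$, which is the usual blow up of $W$. The remaining
chart is disjoint from $W^+$ and has transversal type
$\frac1w(-1,1,\dots,1)$. It is terminal by the Reid--Tai criterion,
since $(w-j)+cj>w$ for $0<j<w$. If $E$ is the exceptional divisor,
then
$$
K_{X^+}+\alpha W^+-\pi^*(K_X+\alpha W)=(c+w-1-\alpha w)E=0.
$$
So $\omega$ has neither a zero nor a pole along $E$. Q.E.D.

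By Hironaka's theorem, a sequence of blow ups with smooth centres of
codimension at least two gives $W\to V$ such that $\chi$ becomes a
morphism $q\colon W\to Y$. Lift this sequence to $X_g$ by Lemma 3.2,
and take a small $\QQ$-factorialization \cite[1.4.3]{BCHM}, which
does not change the smooth locus. We obtain a $\QQ$-factorial regular
$\omega$-pair $(X,W)$. The group $\mathop{\rm Pic}W$ is generated by
the hyperplane class and the exceptional divisors. Therefore the
restriction
\begin{equation}\label{pic}
\mathop{\rm Pic}X\otimes\QQ\to\mathop{\rm Pic}W\otimes\QQ
\end{equation}
is surjective. If $d=r$, then $X_g=\PP$, the variety $X$ is terminal,
and $X\to\PP$ is an isomorphism outside the union $\Sigma$ of the
images of the centres.

\section{Extension of Mori structures. II.\\ Two minimal model programs}

In this section we complete the proof of Theorem 4. A divisor and its
direct images under birational contractions are denoted by the same
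letter when no confusion can arise.\vspace{0.3cm}

{\bf 4.1. Contractions which are finite on the divisor.}

{\bf Lemma 4.1.} {\it Let $(X,W)$ be an $\omega$-pair and $X\to B$ a
morphism with connected fibres onto a normal variety of dimension
$M$. If $W$ dominates $B$, then the pair is ruled.}

{\bf Proof.} The generic fibre $C$ is a smooth curve, and
$W\cdot C$ is a positive integer. By (\ref{K}),
$-\deg K_C=\alpha\,W\cdot C>0$. Hence $\alpha\,W\cdot C=2$, and
$W\cdot C=1$ since $\alpha>1$. Q.E.D.

{\bf Lemma 4.2.} {\it Let $(X,W)$ be a regular $\omega$-pair and
$\varphi\colon X\to\overline X$ the contraction of an extremal ray
$R$. Assume that $\varphi$ contracts no curve in $W$. Then either the
pair is ruled, or $W\cdot R=0$ and $\varphi$ is birational with
exceptional locus disjoint from $W$.}

{\bf Proof.} Clearly $W\cdot R\geq0$. If $W\cdot R=0$, then all
contracted curves are disjoint from $W$, and the second alternative
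holds. Let $W\cdot R>0$. Then $W$ is $\varphi$-ample and meets each
fibre in a finite set, so all fibres have dimension at most one. If
$\varphi$ is not birational, Lemma 4.1 applies.

Assume that $\varphi$ is birational, and pass to the algebraic
closure of $k$. Let $\nu\colon C\to X$ be the normalization of a
contracted irreducible curve. This curve meets $W$, hence the smooth
locus of $X$. Therefore
${\cal N}=\nu^*\OO_X(K_X)/{\rm torsion}$ is a line bundle, and for
sufficiently divisible $j$ there is a non-zero map
${\cal N}^j\to\nu^*\OO_X(jK_X)$. As $W$ is Cartier,
$$
\deg{\cal N}\leq K_X\cdot C=-\alpha\,W\cdot C<-1.
$$
So $H^1(C,{\cal N})\neq0$. The map $\OO_X(K_X)\to\nu_*{\cal N}$ has a
cokernel with finite support, and $R^2\varphi_*$ vanishes on coherent
sheaves. Hence $R^1\varphi_*\OO_X(K_X)$ surjects onto
$H^1(C,{\cal N})$. But $X$ has rational singularities, so
$R^1\varphi_*\OO_X(K_X)=0$ by the Grauert--Riemenschneider theorem.
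This is a contradiction. Q.E.D.\vspace{0.3cm}

{\bf 4.2. Divisors which are ample on $W$.} We will use the following
remark. Let $A$ be nef on $X$, let $\varepsilon>0$, and assume that
$B=A+\varepsilon W$ is ample on $W$. Then $B$ is non-negative both on
curves in $W$ and on all other curves. So $B$ is nef, and
\begin{equation}\label{big}
B^{M+1}=B^M\cdot A+\varepsilon B^M\cdot W\geq\varepsilon(B|_W)^M>0.
\end{equation}

{\bf Proposition 4.1.} {\it Let $(X,W)$ be a $\QQ$-factorial regular
$\omega$-pair and $A$ a $\QQ$-divisor on $X$ such that $A|_W$ is
ample. Then there is a crepant birational contraction
$X\dashrightarrow X'$ onto a $\QQ$-factorial projective variety,
which is an isomorphism near $W$, such that either $(X',W)$ is ruled
or $A$ is nef on $X'$.}

{\bf Proof.} Choose an ample divisor $A_0$ on $X$, and for real $s$
set
$$
A_s=(1-s)A_0+sA,\qquad B_s=A_s+\varepsilon W.
$$
Here $\varepsilon>0$ is rational and so small that $B_s|_W$ is ample
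for all $s\in[0,1]$. Put $c=\alpha/\varepsilon$. By (\ref{K}),
\begin{equation}\label{adj}
cA_s\sim_{\RR}K_X+cB_s.
\end{equation}

{\it Step 1: the program.} Start with $X_0=X$. Suppose that we have a
crepant birational contraction $X\dashrightarrow X_i$, which is an
isomorphism near $W$, and that $A_s$ is nef on $X_i$ for some
$s\in[0,1]$. Let $s_i$ be the largest such $s$. If $s_i=1$, we stop.

Let $s_i<1$. By (\ref{big}), $B_{s_i}$ is nef and big on $X_i$. So
$cB_{s_i}\sim_{\RR}\Delta+H$, where $H$ is ample, $\Delta\geq0$ and
$(X_i,\Delta)$ is klt. For $s'>s_i$ close to $s_i$, formula
(\ref{adj}) gives $cA_{s'}\sim_{\RR}K_{X_i}+\Delta+H'$ with $H'$
ample. By the cone theorem there are only finitely many
$A_{s'}$-negative extremal rays, and each can be contracted. Since
$s_i$ is maximal, one of them, $R_i$, satisfies
$$
A_{s_i}\cdot R_i=0,\qquad A_s\cdot R_i<0\quad\mbox{for all }s>s_i.
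$$
Its contraction is finite on $W$, because $A_{s_i}|_W$ is ample. If
$(X_i,W)$ is ruled, we stop. Otherwise, by Lemma 4.2, the contraction
is birational, its exceptional locus is disjoint from $W$, and
$W\cdot R_i=K_{X_i}\cdot R_i=0$. Let $X_{i+1}$ be the result of the
divisorial contraction or of the flip \cite[1.4.1]{BCHM}. This step
is crepant, so $(X_{i+1},W)$ is again a $\QQ$-factorial regular
$\omega$-pair. The divisor $A_{s_i}$ is nef on it, so
$s_{i+1}\geq s_i$.

{\it Step 2: termination.} Assume that the process is infinite, and
let $s^*=\lim s_i$. The map $X\dashrightarrow X_i$ is
$B_{s_i}$-non-positive, so it preserves the volume of $B_{s_i}$. By
(\ref{big}),
$$
{\rm vol}_X(B_{s_i})\geq\varepsilon\min_{0\leq s\leq1}(B_s|_W)^M>0.
$$
By continuity of the volume, $B_t$ is big on $X$ for some rational
$t>s^*$. Choose an effective $\Gamma\sim_{\QQ}cB_t$ and a number
$0<\eta<1$ such that $(X,\eta\Gamma)$ is klt. All steps are
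$(K+\eta\Gamma)$-negative. Hence all pairs $(X_i,\eta\Gamma)$ are
klt. Since each step increases some discrepancy and decreases none,
the models $X_i$ are pairwise distinct.

Fix $i$ so large that $(1-\eta)s_i+\eta t>s^*$. As $B_{s_i}$ is nef
and big on $X_i$, there is an effective $\Theta\sim_{\RR}cB_{s_i}$,
containing a general ample $\QQ$-divisor, such that
$(X_i,\eta\Gamma+\Theta)$ is klt. For $0\leq\tau\leq\eta$ set
$\Delta_\tau=\tau\Gamma+(1-\tau)\Theta$. These boundaries are klt and
contain a fixed ample divisor, and
$$
K_{X_i}+\Delta_\tau\sim_{\RR}cA_{(1-\tau)s_i+\tau t}.
$$
For every $j\geq i$ we have $s_j=(1-\tau)s_i+\tau t$ with some
$\tau\in[0,\eta]$. Then $X_j$ is a weak log canonical model of
$(X_i,\Delta_\tau)$. But the pairs in such a segment have only
finitely many weak log canonical models \cite[Theorem E]{BCHM}. This
contradiction proves the proposition. Q.E.D.\vspace{0.3cm}

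{\bf 4.3. The adjoint program.} Let $(X,W)$ and $q\colon W\to Y$ be
as at the end of Sec.~3. Since $Y$ is terminal, $K_W=q^*K_Y+E$, where
$E\geq0$ contains every $q$-exceptional divisor. Choose an ample
divisor $P$ on $S$ such that $L=\lambda^*P-K_Y$ is ample. Since $Y$
is $\QQ$-factorial, there is an effective exceptional $\QQ$-divisor
$F$ with $q^*L-F$ ample and $2F\leq E$. By (\ref{pic}), there is a
$\QQ$-divisor $A$ on $X$ with $A|_W\sim_{\QQ}q^*L-F$. Set
$$
D_t=K_X+W+tA\sim_{\QQ}tA-\frac1\theta W
\sim_{\QQ}\frac{1}{\theta+1}\bigl(K_X+(\theta+1)tA\bigr).
$$
Then
\begin{equation}\label{onW}
D_t|_W\sim_{\QQ}q^*\bigl(\lambda^*P+(t-1)L\bigr)+(E-tF).
\end{equation}
So the ample model of $D_t|_W$ is $S$ for $t=1$ and $Y$ for
$1<t\leq2$. In particular, $D_t|_W$ is big for all $t>1$.

Apply Proposition 4.1 to $D_{t_0}$, where $t_0>2$ is so large that
$D_{t_0}|_W$ is ample. If we reach a ruled pair, the case (a) holds.
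Otherwise, replacing $X$, we may assume that $D_{t_0}$ is nef. By
(\ref{big}), the divisor $t_0A\sim_{\QQ}D_{t_0}+W/\theta$ is then nef
and big. Thus $(\theta+1)D_t$ is, for every $t>0$, the log canonical
class of a klt pair with big boundary.

We can therefore run the $D_1$-minimal model program with scaling of
$A$, and it terminates \cite[1.4.2]{BCHM}. Each of its rays is
$D_1$-negative and $D_t$-trivial for some $t>1$. Hence it is
$W$-positive, and negative for both $K$ and $K+W$. So $W$ is not
contracted, and the program ends with an $\omega$-pair $(X',W')$.
There is a rational $t'>1$ such that $X\dashrightarrow X'$ is
$D_t$-non-positive for $1\leq t\leq t'$, the divisor $D_{t'}$ is nef
on $X'$, and one of two cases holds:

(1) $D_{t'}$ is a pull back under a contraction $X'\to B$ of fibre
type;

(2) $D_1$ is nef on $X'$.

{\bf Lemma 4.3.} {\it For rational $t\in[1,t']$, sufficiently
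divisible multiples of $D_t|_W$ and $D_t|_{W'}$ have the same spaces
of sections.}

{\bf Proof.} Let $\Xi\subset X'$ be the complement of the open set
over which all steps are isomorphisms. The steps are
$(K+W)$-negative and $(X,W)$ is canonical. So every divisor with
centre in $\Xi$ has positive discrepancy with respect to $(X',W')$
\cite[3.38]{KM}. Suppose that $\Xi$ contains a prime divisor $C$ of
$W'$. Then $X'$ is terminal at the generic point of $C$, which has
codimension two, so $X'$ is smooth there. The blow up of $C$ has
discrepancy $1-{\rm mult}_C\,W'\leq0$, a contradiction. Thus
$\Xi\cap W'$ has codimension at least two in $W'$.

On a common resolution of $X$ and $X'$, the difference of the two
pull backs of $D_t$ is effective and lies over $\Xi$. Its restriction
to the strict transform of $W$ is therefore effective and exceptional
over the normal variety $W'$. Such a divisor does not change the
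spaces of sections. Q.E.D.\vspace{0.3cm}

{\bf 4.4. End of the proof of Theorem 4.} In the case (1), the
divisor $D_{t'}|_{W'}$ is big by Lemma 4.3. So $W'\to B$ is
generically finite, $\dim B=M$, and $(X',W')$ is ruled by Lemma 4.1.

Consider the case (2). Fix a rational $t$ with $1<t<\min(2,t')$. By
the base point free theorem, $D_t$ and $D_1$ define contractions
$$
\psi\colon X'\to Z,\qquad X'\to T.
$$
The first is birational, since $D_t=D_1+(t-1)A$ is big. As $D_t$ is a
positive combination of the nef divisors $D_1$ and $D_{t'}$, the
second factors through a morphism $\mu\colon Z\to T$. The relation
$$
\frac{t-1}{\theta}\,W'\sim_{\QQ}D_t-tD_1
$$
shows that $W_Z=\psi_*W'$ is $\QQ$-Cartier and $\mu$-ample, and that
$W'=\psi^*W_Z$. In particular $W'$ is not contracted. By (\ref{K}),
$\psi$ is crepant for $K_{X'}$ and for $K_{X'}+W'$. Hence $(Z,W_Z)$
is an $\omega$-pair, and $-K_Z$ is $\mu$-ample.

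The variety $W_Z$ is normal and $W'\to W_Z$ is birational, so $W_Z$
is the ample model of $D_t|_{W'}$. By Lemma 4.3 and (\ref{onW}), we
get $W_Z=Y$, and the induced map $V\dashrightarrow Y$ is $\chi$. The
same argument for $D_1$ shows that $\mu|_Y$ is the composition of
$\lambda$ with a finite morphism $S\to T$.

If $\mu$ were birational, then $Y$ would be an effective exceptional
$\mu$-ample divisor, contrary to the negativity lemma
\cite[3.39]{KM}. So all fibres of $\mu$ have positive dimension and
meet $Y$. Thus $S\to T$ is surjective, and a general fibre of $\mu$
has dimension $M+1-\dim S\geq2$. Its intersection with the ample
divisor $Y$ is connected. Hence $S\to T$ is birational, and is an
isomorphism because $T$ is normal. We have obtained the case (b).

All the maps used in this section are $K$-non-positive birational
contractions. Together with the last sentence of Sec.~3, this gives
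the final assertion of the theorem. Q.E.D. for Theorem 4.

\end{document}
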